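\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}

\newcommand{\sub}[1]{\medskip\refstepcounter{theorem}\noindent\textbf{\thetheorem. #1.}\ }
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\jj}{\mathfrak{j}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
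\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Homotopy exponents of elliptic complexes]{Homotopy exponents of elliptic complexes with torsion free loop space homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a simply connected, rationally elliptic finite complex and let $p$ be any prime. We prove that $X$ has a homotopy exponent at $p$, as Moore's conjecture predicts, whenever the homology of $\Omega X$ has no $p$-torsion. This applies at every prime to all simply connected closed manifolds with the cohomology ring of a product of spheres, complex projective spaces and complex flag manifolds. The same conclusion holds if $\Omega X$ is homotopy nilpotent. For an arbitrary elliptic complex, the exponent of the $p$-torsion in $\pi_n X$ is shown to grow at most polynomially in $n$.
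\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The homotopy groups of a simply connected finite complex are finitely generated \cite{Ser51}, but they are not completely known for any such complex that is not contractible. One therefore looks for properties which hold in all degrees at once. James \cite{Jam57} and Toda \cite{Tod56} found such a property of spheres: a single power of $p$ kills the $p$-torsion in all the homotopy groups of a given sphere. A space with this property is said to have a \emph{homotopy exponent} at $p$. The best power at odd primes was determined by Cohen, Moore and Neisendorfer \cite{CMN79, Nei10}.

A simply connected finite complex $X$ is \emph{elliptic} if $\pi_*X\otimes\Q$ is finite dimensional, and \emph{hyperbolic} otherwise. Moore conjectured that $X$ has a homotopy exponent at $p$ if and only if it is elliptic \cite{NeSe82, Sel88}. This paper concerns the assertion that elliptic complexes have exponents.

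Two general results in this direction are classical. Long \cite{Lon78} proved the assertion for finite $H$-spaces, and this was extended to larger $H$-spaces in \cite{Sta02, CPSS08}. McGibbon and Wilkerson \cite{McW86} proved it for each elliptic $X$ at all but finitely many primes. They showed that at these primes $\Omega X$ is a product of spheres and loop spaces of spheres.

Loop space decompositions have also settled the conjecture for several families. These include odd primary Moore spaces \cite{Nei10} and various polyhedral products \cite{HST19, Eld26}. For highly connected manifolds, decompositions were found by Beben and Theriault \cite{BeTh14} and by Basu and Basu \cite{BaBa18}. Basu \cite{Bas19} treated $(n-1)$-connected $(2n+1)$-manifolds, computing their homotopy groups away from the torsion primes by means of the loop space homology.

At small primes the loop space need not split into spheres and loop spaces of spheres, even when its homology is torsion free. An example is $\Omega SU(3)$ at the prime $2$. For hyperbolic complexes with torsion free loop space homology there are results of Selick \cite{Sel83} and Stelzer \cite{Ste04}. In this paper we settle the elliptic case, by a method which does not decompose the loop space.

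Say that $X$ has an \emph{eventual exponent} at $p$ if, for some $j$ and $e$, the $p^e$-th power map of $\Omega^jX_{(p)}$ is null homotopic. For a simply connected finite complex this implies a homotopy exponent. Our main result is the following (see Theorem \ref{main}).

\begin{thma}
Let $X$ be an elliptic complex and $p$ any prime. If $H_*(\Omega X;\Z)$ has no $p$-torsion, then $X$ has an eventual exponent at $p$. In particular, Moore's conjecture holds for $X$ at $p$.
\end{thma}

The hypothesis holds at all the primes covered by \cite{McW86}, so Theorem A replaces their condition that $p$ be large by a condition on homology. This condition can often be read off from the cohomology ring (see Corollary \ref{ci}). For instance, a simply connected closed manifold whose integral cohomology ring is that of a product of spheres, complex projective spaces and complex flag manifolds has an exponent at every prime, however its cells are attached.

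The method also gives two results in which torsion is allowed (see Theorems \ref{nilp} and \ref{poly}).

\begin{thmb}
Let $X$ be an elliptic complex and $p$ any prime.\\
(a) If $\Omega X_{(p)}$ is homotopy nilpotent, then $X$ has an eventual exponent at $p$.\\
(b) In all cases there is a constant $c$ such that, for every $n\geq2$, the $p$-torsion subgroup of $\pi_nX$ has exponent at most $n^c$.
\end{thmb}

Here homotopy nilpotent means that some iterated commutator map is null. Part (a) contains Long's theorem, since the loop space of an $H$-space is homotopy commutative. Part (b) extends to all elliptic complexes the kind of bound which Barratt \cite{Bar60} proved for suspensions of finite order. We do not prove the conjecture for all elliptic complexes. In particular, the mod $2$ Moore spaces are covered only by part (b).

The proofs begin by comparing $X$, through fibrations with well understood fibres or bases, with a map that factors through a finite complex $T$ with $p$-torsion homology. This reduces the problem to showing that the elements of the group $[\Omega T,\Omega X]$ have finite order. We then show that an element has finite order if its iterated commutators with $\Omega X$ vanish. In the torsion free case we verify this condition for a power of each element, by expressing the conjugation action of $\Omega X$ through actions on finite spectra. The use of the nilpotence theorem to control commutators goes back to work of Hopkins on finite $H$-spaces \cite{Hop89}.

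\begin{notation}
The prime $p$ is fixed. Ring spectra are $E_1$-rings, and limits and colimits are homotopy limits and colimits. We write $MU$ for $p$-local complex bordism and $K(h)$ for Morava $K$-theory, with $K(0)=H\Q$ and $K(\infty)=H\F_p$. Each $K(h)$ is an $E_1$-algebra over $MU$ \cite{Ang08}. Elements of graded objects are homogeneous, and commutativity is understood in the graded sense.
\end{notation}

\sub{Organisation of the paper}
Section \ref{powers} contains the results on ring spectra that we need. In Section \ref{torsion} we study maps out of the loop space of a torsion complex. Section \ref{fibrations} constructs the comparison fibrations and proves Theorem B. In Section \ref{homology} we analyse torsion free loop space homology and construct the finite spectra mentioned above. Theorem A is proved in Section \ref{exponents}.

\section{Powers of elements in ring spectra}\label{powers}

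In this section all spectra are $p$-local, and $S$ is the $p$-local sphere. We use the following forms of the nilpotence theorem. The first two are from \cite{DHS88} and the others are from \cite{HS98}.

\begin{enumerate}
\item[(N1)] An element in the homotopy of a ring spectrum is nilpotent if its $MU$-Hurewicz image is zero.
\item[(N2)] If $E$ is bounded below and $f:\Sigma^dE\to E$ is zero on $MU_*E$, then $f$ acts locally nilpotently on $\pi_*E$.
\item[(N3)] An element in the homotopy of a ring spectrum is nilpotent if its $K(h)$-Hurewicz image is nilpotent for every $0\leq h\leq\infty$.
\item[(N4)] A thick subcategory which contains a finite spectrum with non-zero rational homology contains $S$.
\end{enumerate}

\sub{Lifting powers to finite limits}
Let $a$ be an element of even degree in a graded ring, let $b$ lie in a bimodule, and put $\delta=[a,-]$. Then
\begin{equation}\tag{$*$}\label{binom}
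\sum_{i=0}^{N-1}a^i\,b\,a^{N-1-i}=\sum_{i=1}^{N}\binom Ni\delta^{i-1}(b)\,a^{N-i}.
\end{equation}
If $b$ is killed by a power of $p$ and by a power of $\delta$, this vanishes when $N$ is a large power of $p$. Replacing $b$ by $\delta b$, we see that $a^N$ then commutes with $b$. The next lemma is a form of a standard argument (compare \cite[\S4]{HS98}).

\begin{lemma}\label{lift}
Let $i\mapsto R_i$ be a diagram of ring spectra, indexed by a finite poset or by a finite complex, such that $p$ is nilpotent in each $\pi_0R_i$. Let $a=(a_i)\in\lim\pi_{2n}R_i$, and suppose that each $[a_i,-]$ is locally nilpotent on $\pi_*R_i$. Then $a^N$ lifts to $\pi_*\lim R_i$ for some power $N$ of $p$.
\end{lemma}

\begin{proof}
The Whitehead towers of the $R_i$ give a multiplicative spectral sequence converging to $\pi_*\lim R_i$. Its $E_2$-term is the cohomology of the indexing object with coefficients in $\pi_*R_i$, so it has finitely many non-zero columns. The operator $[a,-]$ is locally nilpotent on $E_2$, and hence the commutator with any surviving power of $a$ is locally nilpotent on $E_r$. By the Leibniz rule and \eqref{binom}, if such a power survives to $E_r$, then a further $p$-power of it survives to $E_{r+1}$.
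\end{proof}

\sub{Powers of primitive elements}
We next show that central primitive elements in $MU$-homology have spherical powers. For endomorphism rings of finite spectra this is a form of the periodicity theorem \cite{HS98}, and \cite{BHLM26} gives an equivariant periodicity theorem. We need the statement for infinite spectra, so we include a proof.

Let $I$ be the fibre of $S\to MU$. Then $I^{\wedge2}=\Sigma^{-2}(MU/S)^{\wedge2}$ has finitely many cells in each dimension, all of positive even dimension.

\begin{lemma}\label{desc}
Let $F$ be a finite skeleton of $I^{\wedge2}$, let $Q$ be the cofibre of $F\to S$, and let $E$ be the free $E_1$-ring on the pointed spectrum $S\to Q$. If $J$ is the fibre of $S\to E$, then $J^{\wedge j}\to S$ is null for some $j$.
\end{lemma}

\begin{proof}
Put $d=\dim F+2$. There is a finite spectrum $V\neq0$ with even cells, and a constant $c$, such that
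\[
\Ext^{s,t}_{MU_*MU}(MU_*,MU_*V)=0\qquad\text{for }t<(d+1)s-c.
\]
Indeed, J.~Smith's construction \cite[\S\S6.4, 8.3]{Rav92}, applied to a large complex projective space, gives a $V$ whose mod $p$ cohomology has no Margolis homology for any prescribed finite set of the operations $P^s_t$, $s<t$, in the algebra of reduced powers. The vanishing line theorem of \cite{MW81} and the algebraic Novikov spectral sequence then give the line above. Hopkins and Smith used such spectra to study the Adams--Novikov vanishing curve (see \cite{Mat17}).

We keep track of filtrations by means of $MU$-synthetic spectra \cite{Pst23}, \cite[\S9, Appendix A]{BHS23}, and use the following facts. The functor $\nu$ preserves cofibre sequences which are short exact on $MU_*$, and preserves smash products of bounded below spectra with even cells. Realization is symmetric monoidal, preserves colimits, and sends $\nu Y$ to $Y$. Writing $S^{s,t}=\Sigma^{-s}\nu S^t$, we have
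\[
[S^{s,t},\nu V/\tau]=\Ext^{s,t}_{MU_*MU}(MU_*,MU_*V).
\]
Finally $\nu V$ is $\tau$-complete, since $V$ is $MU$-nilpotent complete. The groups $[S^{s,t},\nu V/\tau^k]$ are built from the groups $\Ext^{s+i,t+i}$ with $i\geq0$. It follows that
\[
[S^{s,t},\nu V]=0\qquad\text{for }t<(d+1)(s-1)-c.
\]

The boundary map $\Sigma^{-1}\nu(MU/S)\to\nu S$ realizes to $I\to S$. Its tensor square restricts to a map $\tilde F=\Sigma^{-2}\nu(\Sigma^2F)\to\nu S$ which realizes to $F\to S$. Form $\tilde Q$, $\tilde E$ and $\tilde J$ from $\tilde F$ as in the statement.

The cells of $\Sigma\tilde F$ are spheres $S^{1,t}$ with $t\leq d$, and the James filtration of $\tilde E$ has quotients $(\Sigma\tilde F)^{\otimes k}$. Thus $\tilde J$ is built from cells $S^{s,t}$ with $s\geq2$ and $t\leq ds$. The cells of $\tilde J^{\otimes j}\otimes\nu V$ therefore satisfy $s\geq2j$ and $t\leq ds+\dim V$. For large $j$ they all lie in the vanishing region, so a null homotopy of $\tilde J^{\otimes j}\otimes\nu V\to\nu V$ can be built cell by cell. Hence $J^{\wedge j}\wedge V\to V$ is null. The spectra having this property for some $j$ form a thick subcategory, and (N4) completes the proof.
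\end{proof}

\begin{theorem}\label{period}
Let $R$ be a bounded below ring spectrum with $p$ nilpotent in $\pi_0R$. Let $z\in MU_*R$ be central, primitive for the coaction of $MU_*MU$, and of even degree. Then some power of $z$ is the Hurewicz image of an element of $\pi_*R$.
\end{theorem}

\begin{proof}
We replace $z$ by a power whenever necessary. For non-empty $U\subset\{1,2,3\}$, the element $z$ gives compatible central elements of the rings $\pi_*(MU^{\wedge U}\wedge R)$. The limit of this punctured cube of spectra is $S/I^{\wedge3}\wedge R$, so by Lemma \ref{lift} we may lift $z$ to its homotopy.

Let $a$ be the image of this lift in $\pi_*(S/I^{\wedge2}\wedge R)$. The map $I^{\wedge3}\to I^{\wedge2}$ is null after smashing with $MU$. So the Hurewicz image of $a$ vanishes in $MU_*(\Sigma I^{\wedge2}\wedge R)$, and lies in the subgroup $MU_*R$. It is equal to $z$, as one sees by applying $MU\wedge S/I^{\wedge2}\to MU\wedge MU\to MU$.

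The element $a$ comes from $\pi_*(Q\wedge R)$ for some $Q$ as in Lemma \ref{desc}, and $MU_*(Q\wedge R)$ injects into $MU_*(S/I^{\wedge2}\wedge R)$. We obtain an element of $\pi_*(E\wedge R)$, again written $a$, with Hurewicz image $1\otimes z$. Note that $E$ is connective and that $MU_*E$ is a tensor algebra on a free $MU_*$-module. Thus $1\otimes z$ is central in
\[
MU_*(E^{\wedge k}\wedge R)=(MU_*E)^{\otimes k}\otimes MU_*R .
\]
By (N2), the commutator with any image of $a$ is locally nilpotent on $\pi_*(E^{\wedge k}\wedge R)$.

Let $a'$ and $a''$ be the two images of $a$ in $\pi_*(E\wedge E\wedge R)$. After passing to a power they commute, by \eqref{binom}. Their difference is nilpotent by (N1), so after passing to a further $p$-power they are equal. Now Lemma \ref{lift}, applied to the punctured cube of the $E^{\wedge U}\wedge R$, lifts a power of $a$ to $S/J^{\wedge(j+1)}\wedge R$. Since $J^{\wedge(j+1)}\to J$ is null, this power has zero boundary in $\pi_*(J\wedge R)$, and so comes from $\pi_*R$. As $MU_*R$ injects into $MU_*(E\wedge R)$, the result follows.
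\end{proof}

\section{Loop spaces of torsion complexes}\label{torsion}

By a \emph{torsion complex} we mean a simply connected finite complex whose reduced integral homology is a finite $p$-group. If $L$ is any connected complex with $p$-torsion reduced homology and $X$ is simply connected, then obstruction theory gives $[L,\Omega X]=[L,\Omega X_{(p)}]$. We use this without further comment.

\begin{lemma}\label{order}
Let $T$ be a torsion complex and $K=\Omega T$.\\
(a) There is a power $q$ of $p$ which annihilates $[\Sigma^2K,B]$ for every space $B$.\\
(b) For each $i\geq2$ there is an $\ell$ such that $\Sigma K^{\wedge(i-1)}\wedge f$ is null whenever $f$ is a composite of $\ell$ maps with null $i$-fold suspensions.
\end{lemma}

\begin{proof}
Suppose that $T$ is built from a point by attaching cones on $M_1,\dots,M_r$. Restrict the path fibration to the stages of this construction and collapse the fibre over the base point. This gives a finite filtration of $\Sigma K$ with quotients $\Sigma M_k\wedge K_+$.

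For (a) take a homology decomposition of $T$. Each $\Sigma^2M_k$ is then a Moore space whose identity map has $p$-power order. The claim follows from the exact sequences of the suspended filtration.

For (b) call a pointed space $B$ \emph{good} if the assertion holds, for some $\ell$, with $B$ in place of $\Sigma K^{\wedge(i-1)}$. The sphere $S^i$ is good, and so is the smash product of a good space with any space.

Let $B'\to B\to B''$ be a cofibration with $B'$ and $B''$ good. If $B'\wedge f$ is null, then $B\wedge f$ factors through the projection to $B''$ smashed with the source of $f$. If also $B''\wedge f'$ is null, it follows that $B\wedge(f\circ f')$ is null. So $B$ is good.

A cell structure on $T$ without $1$-cells filters $\Sigma K$ with quotients $S^d\wedge K_+$, where $d\geq2$. Hence $\Sigma K\wedge B$ is good whenever $\Sigma^2B$ is. Starting from $S^i$, we find that $\Sigma^{i-k}K^{\wedge k}$ is good for $k\leq i-1$.
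\end{proof}

\begin{defn}
A space $X$ has the \emph{finite order property} if, for every torsion complex $T$, each element of the group $[\Omega T,\Omega X]$ has $p$-power order.
\end{defn}

We write $J_kS^{2n}$ for the $k$-th stage of the James construction.

\begin{lemma}\label{closure}
Let $F\to E\to B$ be a fibration.\\
(a) If $F$ and $B$ have the finite order property, then so does $E$. If $E$ has it, then so does $F$.\\
(b) If two of the three spaces have eventual exponents, then so does the third.\\
(c) Odd spheres and the spaces $J_{p^t-1}S^{2n}$ have both properties.
\end{lemma}

\begin{proof}
Part (a) follows from Lemma \ref{order}(a) and the exact sequence
\[
[K,\Omega^2B]\to[K,\Omega F]\to[K,\Omega E]\to[K,\Omega B].
\]
For (b), suppose that the power maps $p^a$ on $\Omega^jB_{(p)}$ and $p^b$ on $\Omega^jF_{(p)}$ are null. Then $p^a$ on $\Omega^jE_{(p)}$ lifts to $\Omega^jF_{(p)}$, so $p^{a+b}$ is null. The other cases follow by rotating the fibre sequence.

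For (c), spheres have eventual exponents by the arguments of James and Toda \cite{Nei10}, and loop spaces have the finite order property by Lemma \ref{order}(a). At odd primes $S^{2n-1}$ is a retract of $\Omega S^{2n}$, and at $2$ it is the fibre of $\Omega S^{2n}\to\Omega S^{4n-1}$. Finally there is the $p$-local James--Toda fibration $J_{p^t-1}S^{2n}\to\Omega S^{2n+1}\to\Omega S^{2np^t+1}$.
\end{proof}

For a pointed map $g:K\to G$ into a loop space, let $c_1(g):K\wedge G\to G$ be the commutator $(k,y)\mapsto g(k)\,y\,g(k)^{-1}y^{-1}$. Define inductively
\[
c_{j+1}(g)=c_j(g)\circ\big(K^{\wedge j}\wedge c_1(g)\big):K^{\wedge(j+1)}\wedge G\to G .
\]

\begin{prop}\label{engel}
Let $K$ and $q$ be as in Lemma \ref{order}. Let $X$ be a finite complex with one $0$-cell and all other cells in dimensions $2,\dots,m$. Let $X'$ be either $X$ or a Postnikov section of $X$. If $g:K\to\Omega X'$ is such that $c_j(g)$ is null, then $g^N=1$ for a power $N$ of $p$ with $N\leq q(qj)^m$.
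\end{prop}

\begin{proof}
Base the space of free maps $\Map(X^{(d)},X')$ at the canonical map, and put
\[
Y_d=\Map_*\big(K,\Map(X^{(d)},X')\big),\qquad\Gamma_d=\pi_1Y_d .
\]
Then $\Gamma_1=[K,\Omega X']$. The base component of $\Map(X,X')$ is equivalent to the monoid $\Aut_1X'$ of self-maps homotopic to the identity. Hence $\Gamma_m=[\Sigma^2K,B\Aut_1X']$, which is annihilated by $q$. Let $M=qp^a$, where $p^a\leq j<p^{a+1}$. It suffices to prove that if $\gamma\in\Gamma_{d-1}$ lies over a power $\bar\gamma$ of $g$, then $\gamma^M$ lifts to $\Gamma_d$.

The group $\Gamma_1$ acts on $\pi_dY_1=[\Sigma^{d-1}K,\Omega X']$ by pointwise conjugation. For $v$ in this group, $(g-1)^jv$ factors through $c_j(g)$ and so is zero. Therefore $(\bar\gamma-1)^j=0$ on $\pi_dY_1$. Also $q$ annihilates $\pi_dY_1$, because $d\geq2$.

Let $\Phi$ be the fibre of $Y_d\to Y_{d-1}$, with base component $s$. The group $\Gamma_{d-1}$ acts on $\pi_0\Phi$, and the stabilizer of $s$ is the image of $\Gamma_d$. Pinching off a sphere from each $d$-cell makes $\pi_0\Phi$ a torsor under a finite product $\Pi$ of copies of $\pi_dY_1$. The two actions are related by $\gamma(v\cdot s')=(\bar\gamma v)\cdot\gamma(s')$. Writing $\gamma s=v\cdot s$ with $v\in\Pi$, we obtain $\gamma^Ms=w\cdot s$, where
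\[
w=\sum_{i=0}^{M-1}\bar\gamma^iv=\sum_{i=1}^{j}\binom Mi(\bar\gamma-1)^{i-1}v .
\]
All these binomial coefficients are divisible by $q$. So $w=0$, and $\gamma^M$ lifts.
\end{proof}

\section{Fibrations associated to elliptic complexes}\label{fibrations}

We now reduce the existence of an exponent to the finite order property. The even rational homotopy groups are removed by sphere bundles, a device used at large primes in \cite{BCHST26}. The odd ones are then pushed into high degrees by fibrations over $J_kS^{2n}$. Both operations keep the complex finite. We refer to \cite{FHT01} for minimal models.

\begin{lemma}\label{realize}
(a) Let $B$ be simply connected and $f:J_kS^{2n}\to B_\Q$. For some $N>0$, the composite of $f$ with the self-map induced by the degree $N$ map of $S^{2n}$ lifts to $B$.\\
(b) If $X$ is a finite complex and $e\in H^{2n}(X;\Q)$, then a non-zero multiple of $e$ is the Euler class of an oriented $S^{2n-1}$-bundle.
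\end{lemma}

\begin{proof}
In (a) there are finitely many successive obstructions, and they lie in reduced cohomology with torsion coefficients. The self-map multiplies $H^{2ni}$ by $N^i$, so each obstruction can be killed in turn.

For (b), a multiple of $e$ is induced by a map $X\to\Omega S^{2n+1}$, by Serre's theorem on maps to odd spheres \cite{Ser53} applied to $\Sigma X$. This map factors through some $J_kS^{2n}$. The space $BSO(2n)_\Q$ is a product of Eilenberg--MacLane spaces, one of which corresponds to the Euler class. Apply (a) to the inclusion of $J_kS^{2n}$ in this factor.
\end{proof}

\begin{prop}\label{moves}
Let $X$ be elliptic. There are simply connected finite complexes and maps $X\leftarrow Y\to Z$ with the following properties.
\begin{enumerate}
\item The map $Y\to X$ is a finite composite of bundle projections with odd spheres as fibres.
\item The map $Y\to Z$ is a finite composite of fibre inclusions of fibrations whose bases have the form $J_{p^t-1}S^{2n}$.
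\item After localization at $p$, the map $Y\to Z$ factors through a map $T\to Z$ from a torsion complex.
\end{enumerate}
\end{prop}

\begin{proof}
After passing to a principal torus bundle we may assume that $\pi_2X$ is finite. The minimal model $(\Lambda V,d)$ then has finitely many generators, all of degree at least $3$.

Suppose there is an even generator, and let $x$ be one of least degree $2n$. Then $dx$ is a decomposable cocycle in $\Lambda V^{<2n}$, an algebra with only odd generators. Adjoin odd generators to this algebra, degree by degree, so as to kill all its cohomology in positive even degrees. The result is a minimal algebra of finite type whose reduced cohomology is odd. Its Quillen model has even generators and hence zero differential, so it is the model of a wedge of spheres. Every decomposable cocycle in it is therefore exact. Thus $dx=dw$, where $w$ involves finitely many of the new generators.

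By Lemma \ref{realize}(b), the new generators of degree less than $2n$ can be adjoined to $\Lambda V$ by successive sphere bundles. One more sphere bundle, with Euler class a multiple of $x-w$, cancels $x$. This lowers the number of even generators by one. Repeating the process gives $Y\to X$ as in (1), where the model of $Y$ has only odd generators $y_1,\dots,y_r$. We list them in order of degree.

Now suppose that $Z_0$ is a simply connected finite complex with model
\[
(\Lambda(y_1,\dots,y_i),d)\otimes(\Lambda W,0),
\]
where $W$ is finite dimensional and lies in odd degrees greater than $\dim Y$. We begin with $Z_0=Y$. Let $|y_i|=2n-1$, and let $Z'$ be the rational space obtained by omitting $y_i$. There is a fibration
\[
(Z_0)_\Q\to Z'\xrightarrow{dy_i}K(\Q,2n).
\]
It is classified by a map to $B\Aut_1((Z_0)_\Q)$, which is $(B\Aut_1Z_0)_\Q$ because $Z_0$ is finite \cite{HMR75}. Restrict this map to $J_kS^{2n}$, with $k=p^t-1$ large, and apply Lemma \ref{realize}(a). We obtain a fibration $Z_0\to Z_1\to J_kS^{2n}$, whose total space is again a simply connected finite complex.

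Rationally $J_kS^{2n}$ is the fibre of the $(k+1)$-st power of the fundamental class of $K(\Q,2n)$. So $(Z_1)_\Q$ is the fibre of the class $(dy_i)^{k+1}$ on $Z'$, which is zero for large $k$. Thus
\[
(Z_1)_\Q\simeq Z'\times S_\Q^{2n(k+1)-1},
\]
and we have lowered $i$ by one. After $r$ steps we reach $Y\to Z$ as in (2), with $\tilde H_iZ$ finite for $i\leq\dim Y$.

Let $T'\to Z$ be the stage of a homology decomposition which carries the homology in degrees at most $\dim Y$. This map is $(\dim Y)$-connected, so $Y\to Z$ lifts to $T'$. The reduced homology of $T'$ is finite, so $T'$ is the product of its localizations. The factor $T=T'_{(p)}$ satisfies (3).
\end{proof}

\begin{theorem}\label{reduce}
An elliptic complex with the finite order property has an eventual exponent.
\end{theorem}

\begin{proof}
Take $X\leftarrow Y\to Z$ and $T$ as in Proposition \ref{moves}. By Lemma \ref{closure}, $Y$ and then $Z$ have the finite order property, and the fibre $F$ of $Y\to Z$ has an eventual exponent. The map $\Omega T\to\Omega Z$ has $p$-power order $N$. Hence the $N$-th power map of $\Omega Y_{(p)}$ lifts to $\Omega F_{(p)}$, and $Y$ has an eventual exponent. By Lemma \ref{closure} again, so does $X$.
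\end{proof}

\begin{theorem}\label{nilp}
If $X$ is elliptic and $\Omega X_{(p)}$ is homotopy nilpotent, then $X$ has an eventual exponent.
\end{theorem}

\begin{proof}
For large $j$, every $c_j(g)$ is null. Apply Proposition \ref{engel} and Theorem \ref{reduce}.
\end{proof}

\begin{theorem}\label{poly}
If $X$ is elliptic, there is a constant $c$ such that the $p$-torsion subgroup of $\pi_nX$ has exponent at most $n^c$ for all $n\geq2$.
\end{theorem}

\begin{proof}
Take $Y$, $Z$ and $T$ as above. Let $P_nZ$ be the $n$-th Postnikov section, and let $g:K=\Omega T\to\Omega P_nZ$ be the natural map. The source of $c_n(g)$ is $n$-connected, so $c_n(g)$ is null. By Proposition \ref{engel}, the image of $\pi_nT\to\pi_nZ$ has exponent at most $q(qn)^m$, where $q$ and $m$ do not depend on $n$.

By Lemma \ref{closure}, for large $n$ a fixed power of $p$ kills both the kernel of $\pi_nY_{(p)}\to\pi_nZ_{(p)}$ and the cokernel of $\pi_nY_{(p)}\to\pi_nX_{(p)}$. The result follows.
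\end{proof}

\section{Loop space homology in the torsion free case}\label{homology}

In this section and the next, $X$ satisfies the hypotheses of Theorem A. We write
\[
G=\Omega X,\qquad A=\Sigma^\infty_+G,\qquad H=MU_*A .
\]
The Atiyah--Hirzebruch spectral sequence collapses. So $H$ is a cocommutative Hopf algebra which is free over $MU_*$, and $H\otimes_{MU_*}\F_p=H_*(G;\F_p)$. It embeds in $MU_*\otimes UL$, where $L=\pi_*G\otimes\Q$ is finite dimensional.

The mod $p$ Betti numbers of $G$ agree with the rational ones, so they grow polynomially. The Hopf algebra $H_*(G;\F_p)$ has finite depth since $X$ is finite \cite{FHLT89}. By F\'elix, Halperin and Thomas \cite{FHT91}, finite depth and polynomial growth imply that $H_*(G;\F_p)$ is finitely generated and left Noetherian.

\sub{The adjoint action}
Let $\bar H$ be the augmentation ideal and $\chi$ the antipode. On an $H$-bimodule we have the action $\ad(a)m=\sum\pm a'm\chi(a'')$. An element $m$ is killed by $\ad(\bar H)$ if and only if it commutes with $H$. We write $\psi$ for the coaction of $MU_*MU$.

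\begin{lemma}\label{gens}
There are algebra generators $z_1,\dots,z_r\in\bar H$ such that, with $V_i$ the $MU_*$-span of $z_1,\dots,z_i$,
\[
\ad(\bar H)z_i\subset V_{i-1},\qquad\psi(z_i)-1\otimes z_i\in MU_*MU\otimes V_{i-1}.
\]
\end{lemma}

\begin{proof}
Let $W$ be a finite skeleton in a minimal cell structure of $\Sigma^\infty G_{(p)}$, whose homology generates $H_*(G;\F_p)$. Then $MU_*W$ is free on the cells, and it generates $H$ by the graded Nakayama lemma. Conjugation gives maps of spectra $W^{\wedge(j+1)}\to A_{(p)}$ which induce
\[
w_j\otimes\dots\otimes w_0\mapsto\ad(w_j)\cdots\ad(w_1)w_0 .
\]
The adjoint action on $UL$ preserves the Poincar\'e--Birkhoff--Witt filtration, whose stages are finite dimensional, and the augmentation ideal raises degrees. So these maps are zero on $MU_*$ for large $j$. List the images of the cells for the remaining $j\geq0$, in order of decreasing $j$, and for each $j$ in order of increasing dimension.
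\end{proof}

\begin{lemma}\label{centre}
Let $k$ be an evenly graded field over $MU_*/p$, and put $H_k=k\otimes_{MU_*}H$. There are a central Hopf subalgebra $Z_k\subset H_k$ and an integer $j$ with $\bar H_k^j\subset\bar Z_kH_k$. Moreover a power of $\ad(\bar H)$ annihilates $H/p$.
\end{lemma}

\begin{proof}
We first show that every $f\in\widetilde{MU}^*(G)$ is nilpotent modulo $p$. We may assume that $f$ has even degree. Let $P_x$ be the space of paths from $x\in X$ to the base point. The ring spectra $MU^{P_x}\wedge\End(S/p)$ form a diagram over $X$ with limit $MU\wedge\End(S/p)$, and $f$ is central in the fibre. Since $X$ is simply connected, Lemma \ref{lift} applies, and a power $f^N$ comes from the limit. Restriction to the constant path shows that it is zero. Hence $f^N$ is divisible by $p$.

Let $V$ be the $k$-span of the $z_i$ in $H_k$. It is stable under $\ad$. Its matrix coefficients are $k$-linear combinations of finitely many elements of $MU^*G=\Hom(H,MU_*)$, namely the coordinates of $a\mapsto\ad(a)z_i$ in a basis of $H$. By the first paragraph they generate a finite dimensional subalgebra $D$ of the dual of $H_k$. This is a sub-bialgebra of the finite dual, hence a Hopf subalgebra, and we obtain a surjection of Hopf algebras $\pi:H_k\to D^*$.

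The algebra $D$ is spanned by the matrix coefficients of finitely many tensor powers of $V$. The ideal $\bar H_k$ acts nilpotently on these, so $\bar H_k^j\subset\ker\pi$ for some $j$. Since $V$ generates $H_k$, the adjoint action on all of $H_k$ factors through $\pi$. So the Hopf kernel $Z_k$ of $\pi$ acts trivially, and is therefore central.

For a surjection of cocommutative Hopf superalgebras over a field, the kernel is generated by the augmentation ideal of the Hopf kernel \cite{New75, Mas05}. This applies over $k=k_0[t^{\pm1}]$ on setting $t=1$, and gives $\ker\pi=\bar Z_kH_k$.

For the last assertion take $k$ to be the graded fraction field of $MU_*/p$, so that $H/p\subset H_k$.
\end{proof}

\sub{Construction of a finite bimodule}
For an $A$-bimodule $C$, let $R(C)$ be its endomorphism ring as a right module. The left action is a ring map $A\to R(C)$.

\begin{prop}\label{finite}
Let $q$ be a power of $p$. There are $A$-bimodules $C_0=A/q,\ C_1,\dots,C_r$ with the following properties.
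\begin{enumerate}
\item $C_i$ is the cofibre of a bimodule map $\zeta_i:\Sigma^{d_i}C_{i-1}\to C_{i-1}$.
\item The Hurewicz image of $\zeta_i$ in $MU_*R(C_{i-1})$ is the image of a positive power of $z_i$.
\item The underlying spectrum of $C_r$ is finite.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\jj_i$ be the two-sided ideal generated by $V_i$. We shall also arrange that $\jj_i$ acts nilpotently on the left of $MU_*C_i$ and of $H_*(C_i;\F_p)$.

Suppose that $C=C_{i-1}$ has been constructed. Put $R=R(C)$, $\jj=\jj_{i-1}$ and $z=z_i^2$. As a bimodule, $C$ is a finite extension of shifts of $A/p$. It follows that $R$ is a finite extension of shifts of $\Hom_{A^{op}}(A,C)=C$. Hence $R$ is bounded below, and both $p$ and $\jj$ have nilpotent image in $MU_*R$. By Lemma \ref{centre}, a power of $\ad(\bar H)$ annihilates $MU_*R$.

We claim that $[z,-]$ is nilpotent on $MU_*R$. After filtering by powers of $\jj$, it suffices to treat a bimodule $M$ with $\jj M=0$ and $\ad(\bar H)^nM=0$. Let $M'$ be the sub-bimodule spanned by the products $am$, where $a\in H$ and $m$ commutes with $H$. By Lemma \ref{gens}, $z$ is central modulo $\jj$, so $[z,am]=[z,a]m=0$. The quotient $M/M'$ is killed by $\ad(\bar H)^{n-1}$, and the claim follows by induction.

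By \eqref{binom}, a power $z'$ of $z$ is central in $MU_*R$. The difference $\psi(z')-1\otimes z'$ lies in the image of $MU_*MU\otimes\jj$, so it is nilpotent, and it commutes with $1\otimes z'$. A further $p$-power of $z'$ is therefore primitive. Theorem \ref{period} gives $\zeta\in\pi_*R$ whose Hurewicz image is a central power of $z$. By (N2), $[\zeta,-]$ is locally nilpotent on $\pi_*R$.

Regard $C$ as a diagram $x\mapsto C_x$ of right $A$-modules over $X$. Its ring of bimodule endomorphisms is $\lim_X\End_{A^{op}}(C_x)$. By Lemma \ref{lift}, a power of $\zeta$ lifts to a bimodule map $\zeta_i$, and we let $C_i$ be its cofibre.

In $MU$-homology and in mod $p$ homology, $\zeta_i$ induces left multiplication by some $z_i^N$. Thus $z_i^{2N}$ kills both homologies of $C_i$, and $\jj$ still acts nilpotently on them. Since $\jj_i^{2N}\subset\jj+Hz_i^{2N}$, so does $\jj_i$. This completes the induction.

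Finally $\jj_r=\bar H$. So $H_*(C_r;\F_p)$ is a finitely generated module over the Noetherian algebra $H_*(G;\F_p)$, and is killed by a power of the augmentation ideal. It is therefore finite dimensional. As $C_r$ is bounded below and its homology groups are finite $p$-groups, it is a finite spectrum.
\end{proof}

\section{Exponents in the torsion free case}\label{exponents}

Fix a torsion complex $T$ and a pointed map $g:K=\Omega T\to G$, and let $q$ be as in Lemma \ref{order}. We shall show that $c_1(g^N)$ becomes null after finitely many suspensions, for some $N$. Since $K$ and $G$ are infinite complexes, it would not be enough to prove that it is null as a map of spectra. We therefore work in a Spanier--Whitehead category of infinite complexes.

\sub{Local systems and monodromy}
Let $\CC$ be the stabilization of the Ind-completion of the $\infty$-category of countable complexes. It is a presentably symmetric monoidal stable $\infty$-category, with unit $\one$. A countable complex $Y$ gives an object $[Y]$ of $\CC$. The functor $[-]$ preserves finite colimits and sends products to tensor products, and
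\[
\pi_0\map([Y],[Y'])=\colim_i\,[\Sigma^iY_+,\Sigma^iY'_+].
\]
Here $\map$ denotes the mapping spectrum. In particular $\map(\one,[Y])=\Sigma^\infty_+Y$. The category $\CC$ is tensored over spectra, and $\Sigma^\infty_+Y\otimes\one\to[Y]$ is an equivalence when $Y$ is finite.

A \emph{local system} is a functor $\NN:X\to\CC$, or equivalently a left $A$-module in $\CC$. We write $\NN_0$ for its value at the base point. Let $P_x$ be the path space used above. Call $\NN$ \emph{regular} if the constant path induces an equivalence
\[
\NN_0\longrightarrow\colim_{x\in X}\,[P_x]\otimes\NN_x .
\]
The term at the base point then defines a \emph{monodromy} $\rho:[G]\otimes\NN_0\to\NN_0$, which is natural in $\NN$.

Regular systems are closed under shifts, cofibres, and tensor products with objects of $\CC$. Since $X$ is finite, a diagram $x\mapsto Y_x$ of countable complexes gives a regular system $[Y_x]$, whose monodromy is induced by the action $G\times Y_0\to Y_0$. A diagram $N$ of finite spectra also gives a regular system $N\otimes\one$. Indeed, by the finiteness of $X$, it is a desuspension of a diagram of finite pointed complexes.

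For regular $\NN$, define an endomorphism of $[K]\otimes\NN_0$ by
\[
u_\NN=(1\otimes\rho)(1\otimes g\otimes1)(\Delta\otimes1)-1 .
\]
Informally, $1+u_\NN$ sends $(k,n)$ to $(k,g(k)n)$. This is a natural endomorphism of an exact functor. So the regular systems for which $u_\NN$ is nilpotent are closed under shifts and cofibres. The difference between $\rho(g\otimes1)$ and the projection to $\NN_0$ factors through the reduced part of $[K]$, so $qu_\NN=0$.

\begin{lemma}\label{linear}
If $N$ is a diagram of finite spectra over $X$ and $Y\in\CC$, then $u_{N\otimes Y}$ is nilpotent.
\end{lemma}

\begin{proof}
We may take $Y=\one$. Let $\OO$ be the commutative ring spectrum $\map([K],\one)$, and let $\bar\OO$ be its augmentation ideal, which is killed by $q$. The endomorphism $u$ is given by an element of $\pi_0(\bar\OO\wedge\End N_0)$, and its powers are computed in the ring $\OO\wedge\End N_0$. Dually, this element is a map $F\to\bar\OO$ from a finite spectrum, and $u^j$ factors through the product map $F^{\wedge j}\to\OO$. By (N3) and the K\"unneth isomorphism, it suffices to prove that each finite subset of $K(h)_*\bar\OO$ generates a nilpotent non-unital subring. This is clear for $h=0$.

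Let $h\geq1$, and let $P_t$ be the space of paths in $T$ from $t$ to the base point. Since $T$ is finite, the diagram $t\mapsto K(h)\wedge\map([P_t],\one)$ has limit $K(h)$. By Lemma \ref{lift}, each central element of $K(h)_*\OO$ has a power which lies in $K(h)_*$. Thus the central elements in the augmentation ideal are nilpotent. This finishes the proof if $p$ is odd or $h=\infty$, since $K(h)_*\OO$ is then commutative.

For $p=2$ and $h<\infty$ one has $xy+yx=v_h\,Q(x)Q(y)$, where $Q$ is a natural derivation with $Q^2=0$ \cite{Wur86, Str99}. So for $x$ in the augmentation ideal, both $Q(x)$ and $x^2$ are central, and hence nilpotent. Given finitely many such $x_i$, the elements $Q(x_i)$ generate a nilpotent ideal. Modulo this ideal the $x_i$ commute and are nilpotent, which proves the claim.
\end{proof}

\sub{The conjugation action}
Let $\MM$ be the regular system $x\mapsto[\Omega_xX]$. Its monodromy is the conjugation action of $G$ on itself.

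\begin{lemma}\label{adnil}
Let $\NN$ be a finite extension of shifts of $\MM$, and let $1\leq h\leq\infty$. Under the action map $A\to\End(\NN_0)$, every $z\in\bar H$ has nilpotent image in $K(h)_*\End(\NN_0)$.
\end{lemma}

\begin{proof}
The assertion says that $z$ acts nilpotently on $K(h)_*\map(Y,\NN_0)$ for every $Y\in\CC$. This is preserved by shifts and cofibres, so we may take $\NN=\MM$. Put $k=K(h)_*$, so that $K(h)_*A=H_k$. Left and right multiplication give commuting maps $\lambda,\mu:A\to\End([G])$. In $K(h)$-homology the action map is
\[
\alpha(w)=\sum\lambda(w')\,\mu(\chi w'').
\]

Let $B=\lim_X\Sigma^\infty_+\Omega_xX$. There is a map from the constant system $B\otimes\one$ to $\MM$. The constant system has trivial monodromy, so by naturality the conjugation map $[G]\otimes B\to[G]$ is homotopic to the projection followed by $B\otimes\one\to[G]$. Multiplying on the right by the variable in $G$, we find that $\lambda$ and $\mu$ agree on $B$.

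Take $Z_k$ as in Lemma \ref{centre}, and let $w\in Z_k$. Apply Lemma \ref{lift} to the diagram $x\mapsto K(h)\wedge\Sigma^\infty_+\Omega_xX$. It shows that $w^N$ comes from $K(h)_*B$ for some power $N$ of $p$. (If $w$ has odd degree, use $w^2$ when $p=2$, and note that $w^2=0$ when $p$ is odd.) Hence $\lambda(w)-\mu(w)$ is nilpotent.

The ring generated by $\lambda(Z_k)$ and $\mu(Z_k)$ is commutative. Modulo its nilradical we therefore have, for $w\in\bar Z_k$,
\[
\alpha(w)\equiv\lambda\Big(\sum w'\chi w''\Big)=0 .
\]
So $\alpha(\bar Z_k)$ consists of nilpotent elements, which are central in $\alpha(H_k)$. Every element of $\bar Z_kH_k$ thus has nilpotent image, and a power of $z$ lies in this ideal.
\end{proof}

\begin{prop}\label{stable}
There are a power $N$ of $p$ and an integer $i$ such that $\Sigma^ic_1(g^N)$ is null.
\end{prop}

\begin{proof}
Take the bimodules of Proposition \ref{finite}, and put $\NN^i=C_i\otimes_A\MM$. Each $\NN^i$ is a finite extension of shifts of $\MM$, so it is regular. We prove by descending induction that $u$ is nilpotent on $\NN^i$.

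Let $N'$ be $C_r$ regarded as a left module, which is a diagram of finite spectra over $X$. The relative tensor product is a colimit over $X$. So the cells of $X$ give a finite filtration of $\NN^r$ whose quotients are shifts of $N'\otimes\MM_0$. Lemma \ref{linear} now settles the case $i=r$.

Suppose that $u$ is nilpotent on $\NN^i$. The map $\zeta_i$ induces a self-map $\zeta$ of $\NN^{i-1}$ with cofibre $\NN^i$. Its effect on $\NN_0^{i-1}$ is obtained from the second of the ring maps
\[
A\to R(C_{i-1})\to\End(\NN_0^{i-1}),
\]
whose composite is the action map. By Proposition \ref{finite}(2) and Lemma \ref{adnil}, it has nilpotent $K(h)$-Hurewicz image for $h\geq1$. The rational homology of $\End(\NN_0^{i-1})$ is zero, as $p$ is nilpotent there. By (N3), some $\zeta^n$ is null on $\NN_0^{i-1}$.

The map $\NN^{i-1}\to\NN^{i-1}/\zeta^n$ is then split injective at the base point. Its target is a finite extension of shifts of $\NN^i$, so $u$ is nilpotent there. By naturality, $u$ is nilpotent on $\NN^{i-1}$.

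Thus $u$ is nilpotent on $\NN^0=\MM/q$. So a power of $u_\MM$ is divisible by $q$, and the next power is zero because $qu_\MM=0$. It follows that $(1+u_\MM)^N=1$ for a large power $N$ of $p$. In other words, the maps $K\times G\to G$ given by
\[
(k,y)\mapsto g(k)^Ny\,g(k)^{-N}\qquad\text{and}\qquad(k,y)\mapsto y
\]
become homotopic in $\CC$. Multiplying by $y^{-1}$, we see that the commutator becomes constant in $\CC$. It is therefore null after finitely many suspensions. Since $\Sigma(K\times G)\to\Sigma(K\wedge G)$ has a section, the same holds for $c_1(g^N)$.
\end{proof}

We can now prove Theorem A.

\begin{theorem}\label{main}
Let $X$ be an elliptic complex such that $H_*(\Omega X;\Z)$ has no $p$-torsion. Then $X$ has the finite order property, and has an eventual exponent at $p$.
\end{theorem}

\begin{proof}
Let $g$, $N$ and $i\geq2$ be as above, and choose $\ell$ by Lemma \ref{order}(b). The map $c_\ell(g^N)$ is a composite of $\ell$ maps with null $i$-fold suspensions. Hence
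\[
c_{i-1+\ell}(g^N)=c_{i-1}(g^N)\circ\big(K^{\wedge(i-1)}\wedge c_\ell(g^N)\big)
\]
has null suspension. Its target $G$ is a retract of $\Omega\Sigma G$, so the map itself is null. By Proposition \ref{engel}, $g^N$ has $p$-power order, and therefore so does $g$. Theorem \ref{reduce} completes the proof.
\end{proof}

The hypothesis of Theorem \ref{main} can be checked on the cohomology ring in the following situation.

\begin{cor}\label{ci}
Let $X$ be a simply connected finite complex with
\[
H^*(X;\Z_{(p)})\cong\Lambda(y_1,\dots,y_a)\otimes\Z_{(p)}[x_1,\dots,x_b]/(f_1,\dots,f_b),
\]
where the $y_i$ have odd degree, the $x_i$ have positive even degree, and the $f_i$ lie in $(x_1,\dots,x_b)^2$. Then $X$ has an eventual exponent at $p$.
\end{cor}

\begin{proof}
The cohomology is finitely generated as a module, so $p,f_1,\dots,f_b$ is a regular sequence and the cohomology is torsion free. For $k=\Q$ or $\F_p$, the Tate resolution shows that $\Tor^{H^*(X;k)}(k,k)$ has Poincar\'e series
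\[
\frac{\prod_i(1+t^{|x_i|-1})}{\prod_i(1-t^{|y_i|-1})\,\prod_i(1-t^{|f_i|-2})}
\]
in the total degree.

The minimal model of $X$ is $\Lambda(y_i,x_i,u_i)$ with $du_i=f_i$. So $X$ is elliptic, and the series above is the Poincar\'e series of $H_*(\Omega X;\Q)$. By the Eilenberg--Moore spectral sequence, the mod $p$ Betti numbers of $\Omega X$ are at most the rational ones. Hence $H_*(\Omega X;\Z)$ has no $p$-torsion, and Theorem \ref{main} applies.
\end{proof}

\end{document}
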